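\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Harm}{Harm}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{introrems}{Remarks}

\title{Groups without free subgroups that act on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely generated, infinite, simple group of homeomorphisms of the real line that has no nonabelian free subgroups. This disproves a conjecture of P~Linnell. Thus D\,W~Morris's theorem that amenable left-orderable groups are locally indicable does not extend to all groups without free subgroups. We show that it does extend to groups that satisfy a law, which answers a question of A~Navas, and to all groups built from these and from amenable groups by extensions and directed unions. In particular, left-orderable $n$--Engel groups are nilpotent.
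\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Throughout, actions on $\R$ are by orientation-preserving homeomorphisms. A group that maps onto $\Z$ acts nontrivially on $\R$ by translations. Morris \cite{Morris} proved that, conversely, a finitely generated amenable group with a nontrivial action on $\R$ must map onto~$\Z$. Some hypothesis is needed here \cite{Bergman}, and Linnell conjectured that it is enough to exclude nonabelian free subgroups. In this paper we give a counterexample, and we also extend Morris's theorem to a larger class of groups.

\begin{defn}\
\begin{itemize}
\item A group is \emph{left orderable} if it has a total order that is invariant under left multiplication, and \emph{bi-orderable} if it has one that is invariant on both sides.
\item A group is \emph{locally indicable} if every nontrivial, finitely generated subgroup maps onto~$\Z$.
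\item A group \emph{satisfies a law} if some nontrivial word in a free group is equal to $e$ under every substitution of elements of the group.
\end{itemize}
\end{defn}

For countable groups, left orderability is equivalent to the existence of a faithful action on $\R$ \cite[Theorem 6.8]{Ghys}.

\begin{introthm}\label{A}
For each $d\ge 2$, there is a finitely generated, infinite, simple, left-orderable group $\Gamma$, such that
\begin{enumerate}
\item $\Gamma$ has no nonabelian free subgroups, and
\item every subgroup of\/ $\Gamma$ that is generated by $d$ elements is bi-orderable.
\end{enumerate}
In particular, a left-orderable group without nonabelian free subgroups need not be locally indicable.
\end{introthm}

\begin{defn}
Let $\CC$ be the smallest class of groups that is closed under subgroups, quotients, extensions and directed unions, and contains
\begin{itemize}
\item[(a)] all amenable groups,
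\item[(b)] all groups that satisfy a law,
\item[(c)] all groups without nonabelian free subsemigroups, and
\item[(d)] the group of increasing, piecewise linear homeomorphisms of $[0,1]$ (with finitely many breakpoints).
\end{itemize}
\end{defn}

\begin{introthm}\label{B}
If a finitely generated group in $\CC$ acts nontrivially on~$\R$, then it maps onto~$\Z$. Hence, every left-orderable group in $\CC$ is locally indicable.
\end{introthm}

\begin{introrems}\
\begin{enumerate}
\item Theorem~\ref{A} disproves \cite[Conjecture 1.1]{Linnell}. We do not know whether there is a finitely presented counterexample.
\item Theorem~\ref{B} contains the theorem of Morris, which is case (a), and that of Linnell \cite[Theorem 1.2]{Linnell}, which covers the class generated by (c) and (d). The case of a law was raised as an open question by Navas \cite[Section 1]{Navas}.
\item The first finitely generated, simple, left-orderable groups were found by Hyde and Lodha \cite{HL}; see also Matte Bon and Triestino \cite{MBT}. We borrow their idea of letting copies of Thompson's group act on overlapping intervals, as directed by a minimal family of labellings. Our labels lie in a sphere instead of a finite alphabet. This allows a copy of Thompson's group to shrink to a point and reappear with the opposite orientation, and it is what forces relations to hold.
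\item The proof of Theorem~\ref{B} uses the compact space of actions from Deroin's proof of Morris's theorem \cite{Deroin}, in the form given to it by Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}.
\end{enumerate}
\end{introrems}

A group is \emph{$n$--Engel} if it satisfies the law $[\dots[[x,y],y],\dots,y]=e$, with $n$ occurrences of~$y$. Locally indicable $n$--Engel groups are known to be nilpotent (see \cite{Glass} and \cite[Section 1]{Navas}). So we have the following consequence, whose second assertion was previously known for $n\le4$.

\begin{introcor}
Every left-orderable group that satisfies a law is locally indicable. Every left-orderable $n$--Engel group is nilpotent.
\end{introcor}

\begin{proof}[Proof of Theorem~\ref{A}]
Each step is carried out in the section named beside it.
\begin{itemize}
\item[\S\ref{LabelSect}] There is a minimal space $\Omega$ of labellings of $\Z$ that contains a $d$--sphere on which reflection is the antipodal map.
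\item[\S\ref{GroupSect}] There is a finitely generated, infinite, perfect group $\Gamma$ with a faithful, piecewise linear action on $\R$ for each labelling in~$\Omega$.
\item[\S\ref{FreeSect}] By the Borsuk--Ulam Theorem, any $d$ elements of $\Gamma$ have a common fixed point in one of these actions. This gives (2). Together with minimality and a uniform version of the Brin--Squier Theorem, it also gives (1).
\item[\S\ref{SimpleSect}] $\Gamma$ is simple. \qedhere
\end{itemize}
\end{proof}

The proof of Theorem~\ref{B} occupies Sections \ref{LawSect} and \ref{WildSect}, which are independent of the first four.

\section{A minimal space of labellings}\label{LabelSect}

Fix $d\ge2$, and use the boundary of a cube as a model of the $d$--sphere:
$$\Sigma=\{\,v=(v_0,\dots,v_d)\in\R^{d+1} \mid \max_i|v_i|=1\,\}.$$

\begin{defn}
A \emph{labelling} is a function $z\colon\Z\to\Sigma$. The labellings form a compact space in the product topology. The \emph{shift} and the \emph{reflection} of $z$ are given by
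$$(Tz)(j)=z(j+2),\qquad \bar z(j)=-z(-j).$$
\end{defn}

\begin{lem}\label{Omega}
There is a closed set $\Omega$ of labellings, invariant under $T^{\pm1}$ and reflection, and a continuous map $\zeta\colon\Sigma\to\Omega$, such that
\begin{enumerate}
\item every $T$--orbit in $\Omega$ is dense in~$\Omega$, and
\item $\zeta(-v)=\overline{\zeta(v)}$ for all $v\in\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
For a finite word $W$ with letters in $\Sigma$, let $\overline W$ be obtained by reversing $W$ and negating each letter. Let $W_0(v)$ be the one-letter word~$v$. Given the words $W_n(v)$, choose a $2^{-n}$--dense subset $\{u_1,\dots,u_m\}$ of~$\Sigma$, and put
$$R_n=W_n(u_1)W_n(u_1)\cdots W_n(u_m)W_n(u_m),\qquad W_{n+1}(v)=\overline{R_n}\,W_n(v)\,R_n .$$
By induction, $W_n(v)$ has odd length $\ell_n$, its middle letter is~$v$, its other letters do not depend on~$v$, and $\overline{W_n(v)}=W_n(-v)$. In particular, $W_{n+1}(v)$ is a concatenation of words of the form $W_n(u)$.

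Let $\zeta(v)$ be the labelling in which every $W_n(v)$ occurs with its center at~$0$. Then $\zeta$ is continuous and satisfies (2). Let $\Omega$ be the closure of the set of all $T^k\zeta(v)$, with $k\in\Z$ and $v\in\Sigma$. It is invariant under reflection, because $\overline{Tz}=T^{-1}\bar z$.

Each $\zeta(v)$ is a concatenation of words of the form $W_{n+1}(u)$, so each of its blocks of length $2\ell_{n+1}$ contains~$R_n$. This is a closed condition, so every $z\in\Omega$ contains every~$R_n$. The two consecutive copies of $W_n(u_i)$ in $R_n$ have centers of opposite parity, so one of them occurs in $z$ with its center at an even integer. Letting $n\to\infty$, we see that the orbit closure of $z$ contains every $\zeta(v)$, and therefore equals~$\Omega$.
\end{proof}

Since $\Omega$ is compact, (1) implies that $\{\,k\in\Z\mid T^kz\in U\,\}$ meets every sufficiently long interval, whenever $z\in\Omega$ and $U$ is a nonempty open subset of~$\Omega$.

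\section{The group}\label{GroupSect}

A homeomorphism is \emph{supported} in a set if it is the identity outside that set. Let $I=[-\frac34,\frac34]$. Let $F$ be the group of piecewise linear homeomorphisms of $\R$ that are supported in~$I$, have finitely many breakpoints, all dyadic, and have slopes that are powers of~$2$. Let $F_n$ be the subgroup of elements supported in $2^{-n}I$.

Each $F_n$ is a copy of Thompson's group, for which we refer to \cite{CFP}. It is finitely generated, and its orbits in the interior of $2^{-n}I$ are dense there. Its commutator subgroup $F_n'$ is perfect, and consists of the elements that are the identity near both ends of $2^{-n}I$. In particular, $F_{n+1}\subset F_n'$.

For $a\in F$ and $r\in[-1,1]$, put
$$a^{(r)}(t)=r\,a(t/r)\quad\text{if } r\ne0,\qquad a^{(0)}(t)=t .$$
Then $a^{(r)}$ is supported in $|r|I$, so $a^{(r)}(t)$ is jointly continuous in $r$ and~$t$. The map $a\mapsto a^{(r)}$ is a homomorphism, and $a^{(-r)}(t)=-a^{(r)}(-t)$.

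We consider families $g=(g_z)_{z\in\Omega}$ of homeomorphisms of~$\R$, multiplied by the rule $(gh)_z=g_z\circ h_z$.

\begin{defn}\
\begin{enumerate}
\item For $a\in F$, a continuous function $f\colon\Sigma\to[-1,1]$, and $p\in\{0,1\}$, define a family $\gamma(a,f,p)$ by
$$\gamma(a,f,p)_z(t)=j+a^{(f(z(j)))}(t-j)\qquad\text{if } j\in p+2\Z \text{ and } |t-j|\le1 .$$
\item Put $m_k(v)=\max\{|v_0|,\dots,|v_k|\}$. Let $\FF$ consist of the coordinate functions $v_0,\dots,v_d$ and the functions
$$q_k(v)=\sgn(v_k)\min\{|v_k|,m_{k-1}(v)\},\qquad 1\le k\le d.$$
All of these are continuous and odd.
\item Let $\Gamma$ be the group generated by all $\gamma(a,f,p)$, with $a\in F$, $f\in\FF$ and $p\in\{0,1\}$.
\end{enumerate}
\end{defn}

Since $a\mapsto\gamma(a,f,p)$ is a homomorphism, $\Gamma$ is finitely generated. We refer to $g\mapsto g_z$ as \emph{the action~$z$}.

\begin{lem}\label{Basic}
Let $g\in\Gamma$.
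\begin{enumerate}
\item The map $(z,t)\mapsto g_z(t)$ is continuous.
\item We have $g_{Tz}(t)=g_z(t+2)-2$ and $g_{\bar z}(t)=-g_z(-t)$.
\item There are finitely many continuous functions $\beta_i\colon\Omega\to\R$, such that $g_z$ is affine on each interval that is disjoint from
$$B_z(g)=\{\,\beta_i(T^kz)+2k \mid k\in\Z,\ \text{all } i\,\}.$$
\item If $g_z$ is the identity for one $z\in\Omega$, then $g=e$.
\end{enumerate}
\end{lem}

\begin{proof}
Statements (1) and (2) are preserved by products, and are immediate for $\gamma(a,f,p)$; the second formula uses that $f$ is odd. For (3), if $g=\gamma(a,f,p)$, use the functions $p+f(z(p))\,c$, where $c$ ranges over the breakpoints of~$a$. For a product $gh$, use the functions associated to~$h$, together with $z\mapsto h_z^{-1}(\beta(z))$ for each function $\beta$ associated to~$g$. Finally, (4) follows from (1), (2), and the density of the orbit of~$z$.
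\end{proof}

Thus every action $z$ is faithful, and $\Gamma$ is left orderable. The functions $\beta_i$ are bounded. Hence the number of points of $B_z(g)$ in an interval is bounded in terms of $g$ and the length of the interval. Also, a compact interval that misses $B_z(g)$ misses $B_{z'}(g)$ for all $z'$ near~$z$.

Let $D$ be the group of homeomorphisms of $\R$ that commute with the reflection in each integer and restrict to an element of Thompson's group on $[0,1]$. We regard its elements as families that do not depend on~$z$.

\begin{lem}\label{D}
$D\subset\Gamma$.
\end{lem}

\begin{proof}
Let $a\in F$ be an odd function. Then $a^{(r)}=a^{(-r)}$, so $\gamma(a,f,p)=\gamma(a,|f|,p)$. For nonnegative $f$ and~$f'$, we have
$$\gamma(a,\max\{f,f'\},p)=\gamma(a,f,p)\,\gamma(a,\min\{f,f'\},p)^{-1}\,\gamma(a,f',p),$$
because, on each interval $[j-1,j+1]$ with $j\in p+2\Z$, the middle factor cancels one of its neighbors. Taking $f=m_{k-1}$ and $f'=|v_k|$, we see by induction that $\gamma(a,m_k,p)\in\Gamma$ for all~$k$. Since $m_d=1$ on~$\Sigma$, this means $\gamma(a,1,p)\in\Gamma$.

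As $a$ ranges over the odd elements of~$F$, we obtain all elements of $D$ whose restriction to $[0,1]$ is supported in $[0,\frac34]$ (for $p=0$) or in $[\frac14,1]$ (for $p=1$). These two subgroups generate~$D$. Indeed, after multiplying by an element of the first, we may assume a given element of $D$ is the identity near~$0$. It can then be conjugated into the second subgroup by an element of the first.
\end{proof}

\begin{cor}\label{Shrink}
Let $a\in F$, $f\in\FF$, $p\in\{0,1\}$ and $n\ge0$. Then $\gamma(a,f,p)$ is conjugate in $\Gamma$ to $\gamma(b,f,p)$, for some $b\in F_n'$. In particular, $\Gamma$ is perfect.
\end{cor}

\begin{proof}
There is an element $\kappa$ of $D$ with $\kappa(j+t)=j+t/2$ for all $j\in p+2\Z$ and $t\in I$. Conjugation by $\kappa$ takes $\gamma(a,f,p)$ to $\gamma(a^{(1/2)},f,p)$. Apply it $n+1$ times, and recall that $F_{n+1}\subset F_n'$.
\end{proof}

\begin{cor}\label{Dense}
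In each action $z$, every orbit of\/ $\Gamma$ is dense in~$\R$.
\end{cor}

\begin{proof}
Let $C$ be a nonempty, closed, invariant set. If $C$ meets an interval $(j,j+1)$, with $j\in\Z$, then it contains $[j,j+1]$, by Lemma~\ref{D}. If $C$ contains an integer~$j$, then it contains $j+I$, because some coordinate of $z(j)$ is~$\pm1$. So $C=\R$.
\end{proof}

\section{The Borsuk--Ulam Theorem and free subgroups}\label{FreeSect}

The Borsuk--Ulam Theorem says that every continuous, odd map from the $d$--sphere to $\R^d$ has a zero.

\begin{lem}\label{BU}
Any $d$ elements of\/ $\Gamma$ all fix $0$ in some action $z\in\Omega$.
\end{lem}

\begin{proof}
For each $g\in\Gamma$, the function $v\mapsto g_{\zeta(v)}(0)$ on $\Sigma$ is continuous and odd, by Lemmas \ref{Omega} and~\ref{Basic}. So any $d$ of these functions have a common zero.
\end{proof}

\begin{cor}
Every subgroup of\/ $\Gamma$ generated by $d$ elements is bi-orderable.
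\end{cor}

\begin{proof}
The subgroup acts faithfully on $\R$, fixing~$0$, by piecewise linear maps whose breakpoints do not accumulate. Its restriction to $[0,\infty)$ has a standard bi-invariant order: a map is positive if, moving right from~$0$, its first slope different from $1$ is greater than~$1$. The same applies to $(-\infty,0]$, and a product of two bi-orderable groups is bi-orderable.
\end{proof}

Brin and Squier \cite{BS} proved that any two increasing, piecewise linear homeomorphisms of $\R$ with finitely many breakpoints satisfy a nontrivial relation. We need the relation to depend only on the number of breakpoints. This is obtained by running their argument over a non-Archimedean field.

\begin{prop}\label{Uniform}
For each $N$, there is a nontrivial element $w$ of the free group of rank two, such that $w(u,v)=e$ for all increasing, piecewise linear homeomorphisms $u$ and $v$ of\/ $\R$ with at most $N$ breakpoints each.
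\end{prop}

\begin{proof}
It suffices to find $n$, such that every such pair satisfies a nontrivial relation of length at most~$n$. Indeed, finitely many nontrivial normal subgroups of a free group have nontrivial intersection, so we can then take $w$ in the normal closure of each nontrivial word of length at most~$n$.

Suppose, instead, that for each $n$ there is a pair $(u_n,v_n)$ with no such relation. Let $K$ be an ultrapower of $\R$ over a nonprincipal ultrafilter on the natural numbers. The two sequences define increasing bijections of the ordered field~$K$, which freely generate a free group~$H$. Each element of $H$ has a finite set of breakpoints in~$K$, and is affine on every convex set that avoids them.

The convex hulls of the $H$--orbits form a partition of $K$ into invariant sets. Call those with more than one point \emph{blocks}. A block $J$ has no largest or smallest point, since such a point would be fixed by~$H$. Each element of $H$ agrees with a unique affine map on some final segment of~$J$, and this defines a homomorphism from $H$ to the affine group of~$K$, which is metabelian. The same is true for initial segments. Therefore, if $h$ is in the second derived subgroup $H''$, then $h|_J$ is supported in some interval $[x,y]\subset J$. In particular, $h$ is trivial on each block that contains none of its breakpoints.

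Choose $h\in H''\smallsetminus\{e\}$ that is nontrivial on as few blocks as possible. Let $J$ be one of these blocks, with $[x,y]$ as above, and choose $k\in H$ with $k(x)>y$. The commutator $[h,khk^{-1}]$ is trivial on~$J$, and on every block where $h$ is trivial. So it is equal to~$e$. In a free group, two conjugate elements that commute are equal. But $h$ and $khk^{-1}$ differ on~$J$. This is a contradiction.
\end{proof}

\begin{prop}
$\Gamma$ has no nonabelian free subgroups.
\end{prop}

\begin{proof}
Suppose $g$ and $h$ freely generate a subgroup $H$ of~$\Gamma$. Choose $u_1,u_2\in H''$ that do not commute; they also freely generate a subgroup. By Lemma~\ref{BU}, there is some $z\in\Omega$, such that $H$ fixes $0$ in the action~$z$.

We claim there are $t\in\R$ and a neighborhood $U$ of~$z$, such that
\begin{equation}\tag{$*$}\label{star}
(u_1)_{z'}(t)=(u_2)_{z'}(t)=t\qquad\text{for all } z'\in U .
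\end{equation}
Choose $\epsilon>0$, such that $(0,\epsilon)$ is disjoint from $B_z(g)\cup B_z(h)$. Write $u_1$ and $u_2$ as words in $g^{\pm1}$ and $h^{\pm1}$, and let $P$ be the finite set of all their terminal subwords, including the empty one. Since $H$ fixes~$0$, there is some $t>0$ with $k_z(t)\in(0,\epsilon)$ for all $k\in P$. Let $J\subset(0,\epsilon)$ be a compact interval that contains all of these points in its interior. For all $z'$ in some neighborhood $U$ of~$z$, Lemma~\ref{Basic} tells us that
\begin{itemize}
\item $k_{z'}(t)\in J$ for all $k\in P$, and
\item $g_{z'}$ and $h_{z'}$ agree on $J$ with affine maps $A$ and $B$ (depending on~$z'$).
\end{itemize}
Applying the letters of $u_i$ one at a time, we find that $(u_i)_{z'}(t)=u_i(A,B)(t)$. The affine group is metabelian, so $u_i(A,B)$ is the identity. This proves \eqref{star}.

Whenever $T^kz\in U$, it follows from \eqref{star} and Lemma~\ref{Basic}(2) that $(u_1)_z$ and $(u_2)_z$ both fix $t+2k$. These integers $k$ have bounded gaps. So $\R$ is a union of compact intervals of bounded length, each invariant under both maps. Restrict the two maps to any one of these intervals, and extend them by the identity. The number of breakpoints of the resulting maps is bounded by some~$N$ that does not depend on the interval. For the word $w$ of Proposition~\ref{Uniform}, we conclude that $w(u_1,u_2)_z$ is the identity on all of~$\R$. Hence $w(u_1,u_2)=e$, by Lemma~\ref{Basic}(4). This is a contradiction.
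\end{proof}

Since $\Gamma$ is nontrivial, finitely generated and perfect, we have already disproved Linnell's conjecture.

\section{Simplicity}\label{SimpleSect}

\begin{lem}\label{Move}
Let $N$ be a nontrivial normal subgroup of\/~$\Gamma$, let $z\in\Omega$, and let $p\in\{0,1\}$. Then $n_z(p)\notin p+2\Z$ for some $n\in N$.
\end{lem}

\begin{proof}
First note that $g_z$ has a fixed point, for every $g\in\Gamma$. Otherwise, we may assume $g_z(t)>t$ for all~$t$. Then $g_{z'}(t)\ge t$ for all $z'\in\Omega$ and all~$t$, since the orbit of $z$ is dense. For $z'=\bar z$, this contradicts Lemma~\ref{Basic}(2).

Thus, if $n_z(p)\ne p$, then the orbit of $p$ under $n_z$ accumulates at a fixed point of~$n_z$, so it is not contained in $p+2\Z$. If the lemma fails, then $N$ must therefore fix~$p$. Being normal, $N$ then fixes the whole $\Gamma$--orbit of~$p$, which is dense by Corollary~\ref{Dense}. So $N$ is trivial.
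\end{proof}

The next proof is a variant of the classical double commutator argument. Our commutators are $[x,y]=xyx^{-1}y^{-1}$.

\begin{prop}
$\Gamma$ is simple.
\end{prop}

\begin{proof}
Let $N$ be a nontrivial normal subgroup, and fix $p\in\{0,1\}$ and $f\in\FF$. For $0<\delta<1$, put
$$J_\delta=[p-\delta,p+\delta],\qquad E_\delta=J_\delta+2\Z .$$
By Lemma~\ref{Move} and compactness, there are $\delta$, elements $n_1,\dots,n_m$ of~$N$, and sets $\Omega_1,\dots,\Omega_m$ that cover~$\Omega$, such that
$$(n_i)_z(J_\delta)\cap E_\delta=\emptyset\qquad\text{for all } z\in\Omega_i .$$
Let $H$ be the subgroup of those $g\in\Gamma$ for which every $g_z$ is supported in~$E_\delta$. Let $H_i$ consist of the elements of $H$ that are the identity on $J_\delta$ for all $z\in\Omega_i$. Each $H_i$ is normal in~$H$, and Lemma~\ref{Basic}(2) implies $H_1\cap\dots\cap H_m=\{e\}$.

By Lemma~\ref{Basic}(1,2), the maps $(n_i^{-1})_z$ are uniformly equicontinuous on~$\R$. So we may choose a positive $\epsilon<\delta/6$, such that they all send intervals of length $2\epsilon$ to intervals of length at most $\delta/2$. Choose $k$ with $2^{-k}<\epsilon$, and let
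$$P=\{\,\gamma(a,f,p)\mid a\in F_k'\,\}.$$
This is a perfect subgroup of~$H$, and its elements are supported in $E_\epsilon$ in every action.

Let $b,c\in P$, and put $x=b\,n_i^{-1}b^{-1}n_i\in N$. In every action, $x$ moves each point by at most $2\epsilon+\delta/2$, so it maps $E_\epsilon$ into~$E_\delta$. Hence $xcx^{-1}\in H$, and $[x,c]\in N\cap H$. For $z\in\Omega_i$, the map $x_z$ agrees with $b_z$ on~$J_\delta$, so $[x,c]_z$ agrees with $[b,c]_z$ on~$J_\delta$. Therefore $[b,c]\in(N\cap H)H_i$. Since $P$ is perfect, this shows
$$P\subset(N\cap H)H_i\qquad\text{for every } i.$$
If $A$ and $B$ are normal subgroups of~$H$, and $P$ is contained in both $(N\cap H)A$ and $(N\cap H)B$, then
$$P=[P,P]\subset(N\cap H)[A,B]\subset(N\cap H)(A\cap B).$$
By induction, $P\subset(N\cap H)(H_1\cap\dots\cap H_m)\subset N$. Now Corollary~\ref{Shrink} implies that $N$ contains $\gamma(a,f,p)$ for all $a\in F$. Since $f$ and $p$ were arbitrary, $N=\Gamma$.
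\end{proof}

This completes the proof of Theorem~\ref{A}.

\section{Ping-pong and laws}\label{LawSect}

In this section, all groups consist of increasing homeomorphisms of~$\R$, and $\Fix(H)$ is the set of points fixed by every element of~$H$. We say that $h$ \emph{displaces} a set $K$ if $h(K)\cap K=\emptyset$.

\begin{lem}\label{Displace}
If $K$ is compact and disjoint from $\Fix(H)$, then there is some $h\in H$, such that $h^n$ displaces $K$ for all $n\ne0$.
\end{lem}

\begin{proof}
The set $K$ meets only finitely many components $J_1,\dots,J_m$ of the complement of $\Fix(H)$, and each of these is $H$--invariant. We may replace each $K\cap J_i$ by its convex hull. An increasing map that displaces an interval has the property that all its nonzero powers do too. So it suffices to find an element that displaces~$K$.

We use induction on~$m$, the case $m=0$ being trivial. Let $L$ be the convex hull of $K\cap J_m$, and let $K'=K\smallsetminus J_m$. Since $H$ has no fixed point in~$J_m$, there is some $k\in H$ that moves $L$ entirely to its right. By induction, some $g\in H$ displaces $K'\cup k(K')$. Then $gk$ and $k^{-1}g$ both displace~$K'$. If neither of them displaced~$L$, then $g$ would send a point of $k(L)$ into~$L$, and a point of $L$ into $k(L)$. This is impossible, because $g$ is increasing.
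\end{proof}

We now play ping-pong for a finite number of steps, as in \cite{BS} and \cite{Navas}. The lemma supplies the players.

\begin{prop}\label{PingPong}
Suppose $\Fix(A)$ and $\Fix(B)$ are unbounded above, but their intersection is not. Then $\langle A,B\rangle$ satisfies no law.
\end{prop}

\begin{proof}
It suffices to consider laws in two variables. Let $w$ be a nontrivial reduced word, made up of $r$ nonzero powers of the two variables in alternation. To the right of $\Fix(A)\cap\Fix(B)$, choose points $t_{-r}<\dots<t_{r+1}$, such that each $[t_i,t_{i+1}]$ meets both $\Fix(A)$ and $\Fix(B)$. Then any product of at most $r$ elements of $A\cup B$ maps $[t_0,t_1]$ into $W=[t_{-r},t_{r+1}]$. Put
\begin{align*}
U&=\{\,t\in W\mid \dist(t,\Fix(A))\le\dist(t,\Fix(B))\,\},\\
V&=\{\,t\in W\mid \dist(t,\Fix(B))\le\dist(t,\Fix(A))\,\}.
\end{align*}
These compact sets cover~$W$. The set $V$ misses $\Fix(A)$, and $U$ misses $\Fix(B)$. By Lemma~\ref{Displace}, there are $a\in A$ and $b\in B$, whose nonzero powers displace $V$ and~$U$, respectively.

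By connectedness, $[t_0,t_1]$ contains a point $t$ of $U\cap V$. Apply the $r$ factors of $w(a,b)$ to $t$ in turn. Each power of $a$ is applied to a point of~$V$, and yields a point of $U\smallsetminus V$. Each power of $b$ is applied to a point of~$U$, and yields a point of $V\smallsetminus U$. So the final point is not in $U\cap V$, and $w(a,b)\ne e$.
\end{proof}

\begin{cor}\label{LawCor}
Suppose $H=\langle s_1,\dots,s_m\rangle$ satisfies a law, and the fixed set of each $s_i$ is unbounded above. Then $\Fix(H)$ is unbounded above.
\end{cor}

\begin{proof}
Use induction on~$m$, with $A=\langle s_1,\dots,s_{m-1}\rangle$ and $B=\langle s_m\rangle$.
\end{proof}

\section{Wild actions and indicable groups}\label{WildSect}

Let $H$ be a finitely generated group. Give the set of actions of $H$ on $\R$ the topology in which $\rho_i\to\rho$ if $\rho_i(h)\to\rho(h)$ uniformly on compact sets, for each $h\in H$. It carries the \emph{translation flow}
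$$(\Phi^t\rho)(h)(x)=\rho(h)(x+t)-t .$$
An action is \emph{minimal} if all orbits are dense, and \emph{cyclic} if it factors through a homomorphism to~$\Z$.

\begin{thm}[{\cite[Theorem 8.5]{DKNP}; see also \cite[Section 2.3]{BGM}}]\label{Harm}
There is a compact, $\Phi$--invariant set $\Harm(H)$ of actions without global fixed points, such that
\begin{enumerate}
\item each action in $\Harm(H)$ is minimal or cyclic, and
\item for every action $\rho$ without global fixed points, there are $\rho'\in\Harm(H)$ and a nondecreasing map $\pi\colon\R\to\R$, with $\pi\circ\rho(h)=\rho'(h)\circ\pi$ for all $h\in H$.
\end{enumerate}
\end{thm}

By compactness, each $h\in H$ has \emph{bounded displacement}: $|\rho(h)(x)-x|$ is bounded independently of $x\in\R$ and $\rho\in\Harm(H)$.

We will also use the following known results.
\begin{itemize}
\item (H\"older; see \cite{Ghys}) A group that acts freely on $\R$ is abelian.
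\item (Margulis \cite{Margulis}) If a group without nonabelian free subgroups acts on the circle, then it preserves a probability measure.
\item (See \cite[Lemma 4.4]{Linnell}, which follows Solodov.) If a group without nonabelian free subsemigroups is generated by finitely many increasing homeomorphisms of~$\R$, each having a fixed point, then it has a global fixed point.
\item (See \cite[Section 2.1]{BGM}.) Suppose a finitely generated group acts on $\R$ without global fixed points. Then either it has a closed, discrete orbit, or all nonempty, closed, invariant sets contain one and the same nonempty set.
\end{itemize}

\begin{defn}\
\begin{enumerate}
\item An action $\rho$ of $H$ on $\R$ is \emph{wild} if it has no global fixed point, and there are a finite generating set $S$ of $H$ and a finite set $E\subset H$, such that $\rho(s)$ has a fixed point in $[x,\max_{h\in E}\rho(h)(x)]$, for all $s\in S$ and $x\in\R$.
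\item A group is \emph{tame} if it has no nonabelian free subgroups, and no finitely generated subgroup of it has a wild action.
\end{enumerate}
\end{defn}

Below, $X$ always denotes a minimal set of the flow $\Phi$ on $\Harm(H)$. We say that $h\in H$ is \emph{syndetic} if there is a constant~$C$, such that $\rho(h)$ has a fixed point in every closed interval of length~$C$, for all $\rho\in X$.

\begin{lem}\label{Synd}\
\begin{enumerate}
\item If $H$ has a wild action, with generating set~$S$, then $X$ can be chosen so that it consists of minimal actions, and every element of $S$ is syndetic.
\item If finitely many syndetic elements have no common fixed point in any $\rho\in X$, then every $\rho\in X$ restricts to a wild action of the subgroup they generate.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $\rho'$ and $\pi$ as in Theorem~\ref{Harm}. Each $\rho'(s)$ has a fixed point. In a cyclic action without global fixed points, an element with a fixed point acts trivially, so $\rho'$ is not cyclic. Hence $\rho'$ is minimal, so $\pi$ has dense image, and is therefore onto. It follows that $\rho'$ is wild, with the same $S$ and~$E$. By bounded displacement, there is a constant~$C$, such that each $\rho'(s)$ has a fixed point in every closed interval of length~$C$. This persists on the closure of the $\Phi$--orbit of~$\rho'$. Let $X$ be a minimal set in this closure. As before, no member of $X$ is cyclic.

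(2) Let $C$ be a constant that works for all the given elements. For each $\rho\in X$, some $h$ in the subgroup satisfies $\rho(h)(0)>C$. By compactness, $h$ can be taken from a finite set~$E$. Since $X$ is $\Phi$--invariant, $\max_{h\in E}\rho(h)(x)>x+C$ for all $x$ and~$\rho$.
\end{proof}

\begin{prop}\label{Trichotomy}
Suppose $H$ has no nonabelian free subgroups, $X$ consists of minimal actions, and $N$ is a normal subgroup of~$H$. Then, for every $\rho\in X$, one of the following holds:
\begin{enumerate}
\item $\rho(N)$ is trivial;
\item $\rho$ restricts to a wild action of some finitely generated subgroup of~$N$;
\item there is a nonzero homomorphism $H\to\R$ that vanishes on every $h$ for which $\rho(h)$ has a fixed point.
\end{enumerate}
\end{prop}

\begin{proof}
Since $X$ is a minimal set, its members all have the same kernel. We work modulo this kernel, and assume $N$ is nontrivial. Note that:
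\begin{quote}
($\dagger$)\quad If $A\subset H$ is invariant under conjugation, and each finite subset of $A$ has a common fixed point in some member of~$X$, then $A\subset\{e\}$.
\end{quote}
Indeed, the fixed points can be translated to~$0$, so, by compactness, all of $A$ fixes $0$ in some member of~$X$. Then $A$ fixes the $H$--orbit of~$0$, which is dense.

\emph{Case 1. For some $n\in N$, the function $\sigma\mapsto\sigma(n)(0)$ takes both signs on~$X$.} By minimality, both signs occur with bounded gaps along every $\Phi$--orbit. So $n$ is syndetic, by the Intermediate Value Theorem. Its conjugates are also syndetic, by bounded displacement. Applying ($\dagger$) to the conjugacy class of~$n$, and then Lemma~\ref{Synd}(2), we obtain (2).

\emph{Case 2. There is no such~$n$.} Write $g\le h$ if $\sigma(g)(x)\le\sigma(h)(x)$ for all $\sigma\in X$ and $x\in\R$. Then $\le$ is a total order on~$N$. Let $A$ be the set of elements of $N$ that have a fixed point in some member of~$X$. In a finite, symmetric subset of~$A$, a fixed point of the largest element is fixed by all the others. So ($\dagger$) implies $A=\{e\}$. Thus $N$ acts freely, and is abelian.

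Fix a nontrivial $n\in N$ with $n\ge e$. By compactness, $n$ moves all points to the right by at least a fixed positive amount. So each $h\in H$ satisfies $n^{-r}\le h\le n^r$ for some~$r$. Since $N$ is abelian, we have
$$n^{-2r}\le hn^kh^{-1}n^{-k}=[h,n]^k\le n^{2r}\qquad\text{for all } k\in\Z .$$
Therefore $[h,n]$ has a fixed point, so $[h,n]=e$. Thus $n$ is central, and $H$ acts on the circle $\R/\langle\rho(n)\rangle$. Margulis's theorem provides an invariant probability measure, which lifts to a $\rho(H)$--invariant measure $\nu$ on~$\R$. The signed $\nu$--measure of the half-open interval from $x$ to $\rho(h)(x)$ does not depend on~$x$. It defines a homomorphism as in (3), whose value on $n$ is~$1$.
\end{proof}

\begin{prop}\label{Tame}
Every group in $\CC$ is tame.
\end{prop}

\begin{proof}
The absence of nonabelian free subgroups is inherited by subgroups, quotients, extensions and directed unions. It holds for groups of types (a)--(d), by \cite{BS} in the last case. So we need only exclude wild actions.

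Tameness clearly passes to subgroups and directed unions. It passes to quotients, because a wild action of a subgroup of a quotient pulls back to a wild action of the group generated by lifts of the elements of~$S$.

Now suppose a finitely generated group~$H$, without nonabelian free subgroups, has a wild action with generating set~$S$. Choose $X$ as in Lemma~\ref{Synd}(1), and fix $\rho\in X$. This action is wild, by Lemma~\ref{Synd}(2). Alternative (3) of Proposition~\ref{Trichotomy} cannot occur, since the homomorphism would vanish on~$S$. So, for each normal subgroup~$N$, either $H/N$ or a subgroup of $N$ has a wild action. It follows that an extension of a tame group by a tame group is tame. It remains to show that $H$ is not a subgroup of a group of type (a), (b), (c) or (d).

(a) Suppose $H$ is amenable. The formula $h\cdot\sigma=\Phi^{\sigma(h)(0)}\sigma$ defines a continuous action of $H$ on~$X$, so there is an invariant probability measure~$\mu$. For $s\in S$, put $c(\sigma)=|\sigma(s)(0)|$. The sequence $\sigma(s^k)(0)$ is monotone and bounded, since $s$ is syndetic. Hence
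$$c(s^k\cdot\sigma)=|\sigma(s^{k+1})(0)-\sigma(s^k)(0)|\to0\qquad\text{as } k\to\infty .$$
By invariance and dominated convergence, $\int c\,d\mu=0$. Since this holds for each $s\in S$, almost every $\sigma$ has $0$ as a global fixed point. This is a contradiction.

(b) By Corollary~\ref{LawCor}, the group $\rho(H)$ satisfies no law, so neither does~$H$.

(c) By the result of Solodov and Linnell stated above, $\rho(H)$ contains a nonabelian free subsemigroup, so $H$ does too.

(d) Suppose $H$ consists of piecewise linear homeomorphisms of $[0,1]$. By (a), the abelian group $H/H'$ has no wild action. So $\rho$ restricts to a wild action of some finitely generated subgroup $A$ of~$H'$.

At each point of $[0,1]$ that is fixed by~$H$, the one-sided slopes define homomorphisms to an abelian group, so $A$ is trivial near that point. Thus $A$ is supported in a compact set that contains no fixed point of~$H$. By Lemma~\ref{Displace}, some conjugate $B=hAh^{-1}$ centralizes~$A$.

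The group $\rho(A)$ has no closed, discrete orbit, because its generators have fixed points, and would therefore fix such an orbit pointwise. So there is a nonempty set $\Lambda$ that lies in every nonempty, closed, $\rho(A)$--invariant set. Now $B$ is generated by elements $b$ for which $\rho(b)$ has fixed points, and each of these fixed sets is $\rho(A)$--invariant. Hence $\rho(B)$ fixes $\Lambda$ pointwise. This is impossible, since $\rho(B)$ is conjugate to $\rho(A)$, which has no global fixed point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $H\in\CC$ be finitely generated, with a nontrivial action on~$\R$. Restricting to a component of the complement of the fixed set gives an action without global fixed points. So $\Harm(H)$ is nonempty, and contains a minimal set~$X$ of the flow.

If $X$ contains a cyclic action, then $H$ maps onto~$\Z$. Otherwise, apply Proposition~\ref{Trichotomy} with $N=H$. Alternative (1) is impossible, and Proposition~\ref{Tame} excludes (2). So $H$ has a nontrivial, finitely generated, torsion-free abelian quotient, and again maps onto~$\Z$.

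The last assertion follows, because each nontrivial, finitely generated subgroup of a left-orderable group in $\CC$ belongs to $\CC$ and acts faithfully on~$\R$.
\end{proof}

\end{document}
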